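# Real forms in many variables: Birch's theorem without genericity, and cubic inequalities in 37 variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a quantitative Oppenheim theorem in every degree. It applies to every nonsingular irrational system of $R$ real forms of degree $d$ in $n\ge d2^dR+R$ variables. In the same range we prove Birch's asymptotic formula and the Hasse principle for every nonsingular system of integral forms. For $d\ge4$ these results were known in this range only under a genericity hypothesis, apart from the case of a single integral form. We also prove that every real cubic form in at least $37$ variables takes arbitrarily small values at nonzero integer points. The previous bound was $358\,823\,708$.

## 1. Introduction

Throughout, $d\ge2$, $|x|$ is the maximum norm, and a *box* is a product of bounded intervals. For a form $G$ of degree $d$ in $n$ variables, and a system $F=(F_1,\dots,F_R)$ of real forms of degree $d$, put
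$$\sigma(G)=\dim\{x\in\mathbb C^n:\nabla G(x)=0\},\qquad \sigma_{\mathbb R}(F)=\max_{\beta\in\mathbb R^R\setminus\{0\}}\sigma(\beta\cdot F).$$
Our basic hypothesis is
$$n-\sigma_{\mathbb R}(F)>d2^dR.\tag{1}$$

Call $F$ *nonsingular* if its Jacobian matrix has rank $R$ at every nonzero complex zero of $F$. In that case $\sigma_{\mathbb R}(F)\le R-1$. Indeed, if $\sigma(\beta\cdot F)\ge R$ and, say, $\beta_R\neq0$, then the cone $\nabla(\beta\cdot F)=0$ meets $F_1=\dots=F_{R-1}=0$ in a nonzero point. By Euler's identity this is a singular zero of $F$. So (1) holds for every nonsingular system with $n\ge d2^dR+R$.

### 1.1. Previous results

**Values of irrational forms.** Margulis [Ma] proved Oppenheim's conjecture that a nondegenerate indefinite irrational quadratic form in at least three variables has dense values at integer points. For definite irrational quadratic forms, Bentkus and Götze [BG] ($n\ge9$) and Götze [Gö] ($n\ge5$) proved the Davenport–Lewis conjecture that the gaps between values tend to zero. Müller [Mü] treated systems of quadratic forms. In higher degree, asymptotic formulae are known for diagonal forms (Freeman [F2]) and for rational forms with an irrational shift $(\mu,\dots,\mu)$ (Chow [C1]).

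**Systems of forms.** Birch [Bi] counted the integer zeros of a nonsingular integral system when
$$n\ge(d-1)2^{d-1}R(R+1)+R.$$
Dietmann [Di] and Schindler [Sc] refined his geometric hypothesis, still with quadratic growth in $R$.

Rydin Myerson reached $n\ge d2^dR+R$ for nonsingular systems with $d=2$ [R1] and $d=3$ [R2]. For $d\ge4$ he reached this range only for systems in a certain Zariski open set [R3], leaving the removal of this hypothesis, with more variables, to future work. His thesis [R0] also treats inequalities with real coefficients, under the same geometric conditions. Recently Kim and Yeon [KY] obtained $n\ge4R+1$ for integral quadratic systems. For a single integral form see [DW].

**Arbitrary real cubic forms.** Pitman [P] proved that every real cubic form in about $1314^{256}$ or more variables takes arbitrarily small values at nonzero integer points. Schmidt [S] proved the corresponding qualitative statement in every odd degree. Freeman [F1] reduced the cubic bound to $359\,551\,882$, and Chow [C2] to $358\,823\,708$. This is the best previous bound known to me.

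### 1.2. New results

**Theorem 1.** *Let $f=(f_1,\dots,f_R)$ be real polynomials of degree $d$ whose leading forms $F$ satisfy (1). Assume:*

**(I)** *for every $\alpha\in\mathbb R^R\setminus\{0\}$, some nonconstant coefficient of $\alpha\cdot f$ is irrational.*

*Let $\mathcal B\subset[-1,1]^n$ and $\Omega\subset\mathbb R^R$ be boxes. Then the image under $F$ of Lebesgue measure on $\mathcal B$ has a bounded continuous density $J$, and*
$$\#\{x\in\mathbb Z^n\cap P\mathcal B: f(x)\in\tau+\Omega\}=\big(\operatorname{vol}(\Omega)\,J(P^{-d}\tau)+o(1)\big)P^{n-dR}$$
*as $P\to\infty$, uniformly in $\tau\in\mathbb R^R$. Moreover $J(F(u))>0$ whenever $u$ is an interior point of $\mathcal B$ at which the Jacobian matrix of $F$ has rank $R$.*

This gives the analogues of the Oppenheim and Davenport–Lewis conjectures for all nonsingular forms in more than $d2^d$ variables.

**Corollary.** *Let $F$ be a real form of degree $d$ that is not a multiple of a rational form, and suppose $n-\sigma(F)>d2^d$.*

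1. *If $F$ takes both signs, then $F(\mathbb Z^n)$ is dense in $\mathbb R$.*
2. *If $F\ge0$ and $\eta>0$, then $[\tau,\tau+\eta]$ meets $F(\mathbb Z^n)$ for all sufficiently large $\tau$.*

The next theorem has no geometric or arithmetic hypothesis.

**Theorem 2.** *Let $C$ be a real cubic form in $n\ge37$ variables. For every $\eta>0$ there is $x\in\mathbb Z^n\setminus\{0\}$ with $|C(x)|<\eta$.*

**Theorem 3.** *Let $F$ be a system of $R$ integral forms of degree $d$ satisfying (1). Let $\mathcal B\subset[-1,1]^n$ be a box with sides of length at most $1$. Then, for some $\delta>0$,*
$$\#\{x\in\mathbb Z^n\cap P\mathcal B:F(x)=0\}=\mathfrak I\mathfrak S P^{n-dR}+O(P^{n-dR-\delta}),$$
*where $\mathfrak I$ and $\mathfrak S$ are the usual singular integral and series. In particular, every smooth complete intersection of $R$ hypersurfaces of degree $d$ in $\mathbb P^{n-1}_{\mathbb Q}$ satisfies the Hasse principle if $n\ge d2^dR+R$.*

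The new cases are $d\ge4$ in Theorem 1, and $d\ge4$, $R\ge2$ in Theorem 3. For example, an arbitrary nonsingular system of ten quartics now needs $650$ variables, where Birch needs $2650$. I do not claim that these numbers of variables are optimal.

Theorems 1 and 3 rest on a sharp bound for Rydin Myerson's *auxiliary inequality*. Put $k=d-1$, let $D_v$ be the derivative in the direction $v$, and define
$$m_G(x_1,\dots,x_k)=\nabla(D_{x_1}\cdots D_{x_k}G)\qquad(x_j\in\mathbb C^n).$$
This map is symmetric and multilinear, and $m_G(x,\dots,x)=k!\,\nabla G(x)$. Give forms the norm $|G|=\frac1{d!}\max|\partial_{j_1}\cdots\partial_{j_d}G|$, and put
$$N^{\rm aux}_G(B)=\#\{x\in(\mathbb Z^n)^k:|x|\le B,\ |m_G(x)|<|G|B^{d-2}\}.$$

**Theorem 4.** *Let $\mathcal K$ be a compact set of real forms of degree $d$, all with $\sigma(G)\le\sigma$. Then for $\varepsilon>0$, $G\in\mathcal K$ and $B\ge1$,*
$$N^{\rm aux}_G(B)\ll_{\mathcal K,\varepsilon}B^{(d-2)n+\sigma+\varepsilon}.$$

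The exponent is optimal up to $\varepsilon$. To see this, let $G$ be a nonsingular form in $n-\sigma$ of the variables, and take $x_1$ supported on the other $\sigma$ coordinates.

### 1.3. Method

The analytic strategy comes from Chow's paper [C1]. Weyl differencing sees only the leading form, so its bounds are uniform in the lower order terms. Restricting a large exponential sum to suitable lines gives simultaneous rational approximations to all its coefficients. The compactness argument of Bentkus, Götze and Freeman then turns irrationality into cancellation.

Chow's leading forms are rational, which lets him use Birch's major arcs. For real leading forms we use the repulsion principle of [BG, Mü, R1] in their place. This requires a bound for the auxiliary inequality, which is the main new ingredient. We bound the dimensions of the jet schemes of $m_G=0$ using roots of unity (§2), and pass to lattice points through Mustață's formula for the log canonical threshold (§3). Sublevel estimates are also derived from dimension bounds, for different maps, in [KY].

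For Theorem 2 we extend a tangent space argument of Davenport [D1] to jets. We combine it with Minkowski's theorem and the minimal vector method of Kempf and Ness [KN].

## 2. Jets of the multilinear system

For $N\ge1$ let $A_N=\mathbb C[t]/(t^N)$. Extend $m_G$ multilinearly over $A_N$, and put
$$Z_N(G)=\{x\in(A_N^n)^k:m_G(x)=0\},\qquad\lambda(G)=\inf_{N\ge1}\frac{\operatorname{codim}Z_N(G)}{N}.$$
Here $Z_N(G)$ is a closed algebraic cone in $\mathbb C^{knN}$. Note that $\lambda(0)=0$, and that $\lambda(cG)=\lambda(G)$ for $c\ne0$.

**Proposition 5.** *Every form $G$ satisfies $\lambda(G)\ge n-\sigma(G)$.*

*Proof.* Choose a linear subspace $L\subset\mathbb C^n$ of dimension $n-\sigma(G)$ that meets the cone $\nabla G=0$ only at $0$. Let $\zeta=e^{2\pi i/k}$. To a polynomial $p(z)$ of degree less than $N$ with coefficients in $L$, associate
$$\iota(p)=\big(p(1+t),\,p(\zeta(1+t)),\dots,p(\zeta^{k-1}(1+t))\big)\in(A_N^n)^k.$$
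The map $\iota$ is linear and injective, so its image has dimension $N\dim L$.

Suppose that $\iota(p)\in Z_N(G)$. Then the vector-valued polynomial
$$h(z)=m_G\big(p(z),p(\zeta z),\dots,p(\zeta^{k-1}z)\big)$$
vanishes to order at least $N$ at $z=1$. Since $m_G$ is symmetric, $h(\zeta z)=h(z)$. So $h$ vanishes to order at least $N$ at every $k$-th root of unity. But $\deg h\le k(N-1)$, and therefore $h=0$.

If $p\ne0$ has leading term $az^r$, then the coefficient of $z^{kr}$ in $h$ is a root of unity times $k!\,\nabla G(a)$. This is nonzero by the choice of $L$. Hence $p=0$.

Thus a linear space of dimension $N\dim L$ meets the cone $Z_N(G)$ only at $0$. It follows that $\operatorname{codim}Z_N(G)\ge N\dim L$. ∎

For $N=1$ this is Birch's device of intersecting with the diagonal.

## 3. From jets to lattice points

Let $\Phi:\mathbb C^M\to\mathbb C^r$ be a nonzero polynomial map with $\Phi(p)=0$. The *log canonical threshold* $\operatorname{lct}_p(\Phi)$ is the supremum of those $s$ for which $|\Phi|^{-2s}$ is integrable near $p$ in $\mathbb C^M$. We use three standard facts.

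**(L1)** (Mustață [Mu, Corollary 0.2].)
$$\inf_{p\in\Phi^{-1}(0)}\operatorname{lct}_p(\Phi)=\inf_{N\ge1}\frac1N\operatorname{codim}\{x\in A_N^M:\Phi(x)=0\}.$$

**(L2)** (Restriction; see [DK, Proposition 2.2].) If $L$ is an affine subspace through $p$ and $\Phi|_L\not\equiv0$, then $\operatorname{lct}_p(\Phi)\ge\operatorname{lct}_p(\Phi|_L)$.

**(L3)** If $\Phi$ and $p$ are real and $0<s<\operatorname{lct}_p(\Phi)$, then $|\Phi|^{-s}$ is integrable near $p$ in $\mathbb R^M$.

We recall the proof of (L3). By Hironaka's theorem, the ideal generated by the components of $\Phi$ has a log resolution $\pi$ defined over $\mathbb R$. At each real point above $p$ there are local coordinates $y_i$, defined over $\mathbb R$, such that on a complex neighbourhood
$$|\Phi\circ\pi|\asymp\prod|y_i|^{a_i},\qquad|\det D\pi|\asymp\prod|y_i|^{b_i}.$$
Complex integrability of $|\Phi|^{-2s}$ forces $b_i-sa_i>-1$ for all $i$. This is exactly the condition for real integrability of $\prod|y_i|^{b_i-sa_i}$. On real points $\pi$ is proper, and is bijective outside null sets, so (L3) follows.

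We need estimates that are uniform in $G$. To get them, we treat the coefficients of $G$ as variables and take a high moment.

**Proposition 6.** *Let $\mathcal K$ be a compact set of real forms of degree $d$, and suppose that $0<\mu<\lambda(G)$ for all $G\in\mathcal K$. Then for $G\in\mathcal K$, $B\ge1$ and $\rho>0$,*
$$\#\{x\in(\mathbb Z^n)^k:|x|\le B,\ |m_G(x)|\le\rho B^k\}\ll_{\mathcal K,\mu}B^{kn}(\rho+B^{-1})^\mu.$$

*Proof.* Let $V_G(\rho)=\operatorname{vol}\{x\in[-1,1]^{kn}:|m_G(x)|\le\rho\}$. We first prove that
$$V_G(\rho)\ll\rho^\mu\qquad(G\in\mathcal K,\ \rho>0).\tag{2}$$
By compactness it suffices to do so for $G$ near a fixed $G_0\in\mathcal K$. Let $D$ be the dimension of the space of forms of degree $d$. Choose $s$ and an integer $\ell\ge1$ with $\mu+D/\ell\le s<\lambda(G_0)$. Consider the polynomial map
$$\Phi(G,x^{(1)},\dots,x^{(\ell)})=\big(m_G(x^{(1)}),\dots,m_G(x^{(\ell)})\big)$$
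on $\mathbb C^D\times(\mathbb C^{kn})^\ell$.

Its restriction to $G=G_0$ is nonzero, and the zero set of this restriction over $A_N$ is $Z_N(G_0)^\ell$. By (L1) and (L2),
$$\operatorname{lct}_{(G_0,0)}(\Phi)\ge\ell\lambda(G_0)>\ell s.$$
By (L3) and homogeneity in the $x$ variables, there is $r>0$ such that $|\Phi|^{-\ell s}$ is integrable on the real set $\{|G-G_0|\le2r\}\times[-1,1]^{kn\ell}$. Markov's inequality gives
$$\int_{|G'-G_0|\le2r}V_{G'}(\rho)^\ell\,dG'\ll\rho^{\ell s}\qquad(\rho>0).$$

Let $|G-G_0|\le r$ and $\rho\le r$. For every real form $G'$ with $|G'-G|\le\rho$ we have $V_G(\rho)\le V_{G'}(c\rho)$, where $c=c(n,d)$. Integrating over these $G'$ gives $\rho^DV_G(\rho)^\ell\ll\rho^{\ell s}$. Hence $V_G(\rho)\ll\rho^{s-D/\ell}\ll\rho^\mu$. The range $\rho>r$ is trivial, so (2) holds.

Now centre a unit cube at each point counted in the proposition. These cubes have disjoint interiors, and their points $y$ satisfy $|y|\le2B$ and $|m_G(y)|\le\rho B^k+O(B^{k-1})$. Rescale by $2B$ and apply (2). ∎

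*Proof of Theorem 4.* We may assume that $\mu=n-\sigma-\varepsilon$ is positive. Apply Propositions 5 and 6 with $\rho=|G|/B$. ∎

*Proof of Theorem 3.* Rydin Myerson [R1, Theorem 1.3] proves the stated asymptotic formula under two assumptions: the $F_i$ are linearly independent, and for some $\kappa>dR$,
$$N^{\rm aux}_{\beta\cdot F}(B)\ll B^{(d-1)n-2^d\kappa}$$
uniformly in $\beta\in\mathbb R^R$ and $B\ge1$.

Condition (1) implies linear independence, since $\sigma(0)=n$. The count vanishes for $\beta=0$ and is unchanged when $\beta$ is rescaled. So Theorem 4, applied to $\mathcal K=\{\beta\cdot F:|\beta|=1\}$, gives the required bound with $2^d\kappa=n-\sigma_{\mathbb R}(F)-\frac12>d2^dR$.

For a smooth complete intersection with points over $\mathbb R$ and every $\mathbb Q_p$, one has $\mathfrak S>0$, and $\mathfrak I>0$ for a suitable box [R1, Theorems 1.1 and 1.3]. The Hasse principle follows. ∎

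## 4. Exponential sums

In §§4–5 we prove Theorem 1 with (1) replaced by
$$\Lambda:=\inf_{\beta\in\mathbb R^R\setminus\{0\}}\lambda(\beta\cdot F)>d2^dR.\tag{3}$$
By Proposition 5, (1) implies (3). The extra generality is needed in §6.

Fix $\kappa$ and $\mu$ with $\kappa>dR$ and $2^d\kappa<\mu<\Lambda$. Implied constants may depend on $f,\kappa,\mu$. Write $e(t)=e^{2\pi it}$, and let $\|\cdot\|$ be the distance to the nearest integer or integer vector. Sums over boxes run over their integer points. For $P\ge1$ and $\beta\neq0$ put
$$S(\alpha)=P^{-n}\sum_{x\in P\mathcal B}e(\alpha\cdot f(x)),\qquad\Delta(\beta)=\max\big(P^{-d}|\beta|^{-1},|\beta|^{1/k}\big).$$
Comparing $|\beta|$ with $P^{-k}$ shows that $\Delta(\beta)\ge P^{-1}$.

Irrationality will save only a factor $o(1)$, so the estimates below must not lose a factor $P^\varepsilon$.

### 4.1. A bound uniform in the lower order terms

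We use Davenport's shrinking lemma [D2, Lemma 12.6]. Let $\Gamma$ be a real symmetric $n\times n$ matrix and let $a\ge2$. Let $\mathcal N(Z)$ count the $x\in\mathbb Z^n$ with $|x|<aZ$ and $\|\Gamma x\|<Z/a$. Then
$$\mathcal N(Z_2)\ll_n(Z_2/Z_1)^n\mathcal N(Z_1)\qquad(0<Z_1\le Z_2\le1).$$

**Lemma 7.** *Let $\beta\ne0$, let $g$ be a real polynomial with $\deg(g-\beta\cdot F)<d$, and let $\mathcal C\subset[-P,P]^n$ be a box. Then, uniformly in $\beta$, $g$ and $\mathcal C$,*
$$W:=P^{-n}\Big|\sum_{x\in\mathcal C}e(g(x))\Big|\ll\Delta(\beta)^{2\kappa}.$$

*Proof.* Put $G=\beta\cdot F$ and $Q=5P$. Define
$$M(B,\eta)=\#\{h\in(\mathbb Z^n)^k:|h|<B,\ \|m_G(h)\|<\eta\},\qquad\nu=Q^{-kn}M(Q,Q^{-1}).$$
Differencing $g$ with steps $h_1,\dots,h_k$ gives $m_G(h)\cdot x$ plus a constant. So $k$ steps of Weyl differencing, followed by summing geometric progressions, give
$$W^{2^k}\ll Q^{-kn}\sum_{|h|\le2P}\ \prod_{i=1}^n\min\Big(1,\frac1{Q\|m_G(h)_i\|}\Big).$$

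For each $h$, let $H_i\in\{1,2,4,\dots\}$ be least such that $\|m_G(h)_i\|<H_i/Q$, and put $H=H_1\cdots H_n$. The product above is $O(H^{-1})$.

The number of $h$ with given $H_1,\dots,H_n$ is $O(Q^{kn}\min(1,H\nu))$. To see this, fix $h_2,\dots,h_k$ and cover the possible residues of $m_G(h)$ modulo $\mathbb Z^n$ by $O(H)$ cubes of side $1/(2Q)$. Among the $h_1$ belonging to one cube, subtract a fixed one from all of them. This gives distinct tuples counted by $M(Q,Q^{-1})$.

With $\theta=2^d\kappa/\mu<1$, we conclude that
$$W^{2^k}\ll\sum_{H_1,\dots,H_n}\min(H^{-1},\nu)\le\nu^\theta\sum_{H_1,\dots,H_n}H^{\theta-1}\ll\nu^\theta.\tag{4}$$

Next let $0<B\le Q$ and $\xi=B/Q$. Each map $h_j\mapsto m_G(h)$ has a symmetric matrix. Apply the shrinking lemma to $h_1,\dots,h_k$ in turn, taking
$$a=Q\xi^{-(j-1)/2},\qquad Z_2=\xi^{(j-1)/2},\qquad Z_1=\xi Z_2$$
at step $j$. This gives
$$\nu\ll B^{-kn}M(B,B^kQ^{-d}).\tag{5}$$

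Choose $c=c(F)>0$ with $|m_G(h)|\le c|\beta||h|^k$, and take $B=\min(Q,(2c|\beta|)^{-1/k})$. If $B<1$, then $\Delta(\beta)\gg1$ and the lemma is trivial. Otherwise, note that $|h|<B$ implies $|m_G(h)|\le\frac12$, and hence $\|m_G(h)\|=|m_G(h)|$. Apply Proposition 6 to $G/|\beta|$, which lies in a fixed compact set, with $\rho=|\beta|^{-1}Q^{-d}$. By (5),
$$\nu\ll\big(|\beta|^{-1}P^{-d}+|\beta|^{1/k}+P^{-1}\big)^\mu\ll\Delta(\beta)^\mu.$$
Since $\mu\theta/2^k=2\kappa$, the lemma follows from (4). ∎

### 4.2. Repulsion

**Lemma 8.** *For $A\ge1$ and $0<\delta\le1$,*
$$\int_{|\alpha|\le A,\ |S(\alpha)|\le\delta}|S(\alpha)|\,d\alpha\ll_A\delta^{1-dR/\kappa}P^{-dR}.$$

*Proof.* We follow [R1]. For $\beta\ne0$,
$$S(\alpha+\beta)\overline{S(\alpha)}=P^{-2n}\sum_{|z|\le2P}\ \sum_{x\in P\mathcal B\cap(P\mathcal B-z)}e\big((\alpha+\beta)\cdot f(x)-\alpha\cdot f(x+z)\big).$$
As a polynomial in $x$, the phase has leading form $\beta\cdot F$. So Lemma 7 gives $|S(\alpha+\beta)S(\alpha)|\ll\Delta(\beta)^{2\kappa}$.

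For $0<u\le1$ let $E_u=\{\alpha:|\alpha|\le A,\ |S(\alpha)|>u\}$. There are constants $c_1,c_2>0$ such that the difference $\beta$ of any two points of $E_u$ satisfies
$$|\beta|\le c_1P^{-d}u^{-1/\kappa}\quad\text{or}\quad|\beta|\ge c_2u^{k/\kappa}.$$
Cover $[-A,A]^R$ by $O_A(u^{-kR/\kappa})$ cubes of side $\frac12c_2u^{k/\kappa}$. The part of $E_u$ in each cube has diameter at most $c_1P^{-d}u^{-1/\kappa}$. Hence $\operatorname{vol}E_u\ll_AP^{-dR}u^{-dR/\kappa}$.

The integral in the lemma is at most $\int_0^\delta\operatorname{vol}(E_u)\,du$. Since $\kappa>dR$, the result follows. ∎

### 4.3. Approximating all the coefficients

The next lemma is a form of [C1, Lemma 3.2] without the factor $P^\varepsilon$. Statements of this kind are known, and we give Chow's proof by restriction to lines.

We use the following one-variable form of Weyl's inequality. If
$$\Big|\sum_{u=1}^Xe(c_0+c_1u+\dots+c_du^d)\Big|\ge\delta X,$$
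then there is a positive integer $q\ll_{\delta,d}1$ with $\|qc_j\|\ll_{\delta,d}X^{-j}$ for $1\le j\le d$. This is [GT, Proposition 4.3], after multiplying $q$ by $d!$ to pass from the binomial basis to monomials.

**Lemma 9.** *Let $g=\sum\omega_{\mathbf i}x^{\mathbf i}$ be a real polynomial of degree at most $d$, and let $\mathcal C\subset[-P,P]^n$ be a box. If $|\sum_{x\in\mathcal C}e(g(x))|\ge\delta P^n$, then there is a positive integer $q\ll1$ with*
$$\|q\omega_{\mathbf i}\|\ll P^{-|\mathbf i|_1}\qquad(1\le|\mathbf i|_1\le d).$$
*Here $|\mathbf i|_1=i_1+\dots+i_n$, and the constants depend only on $\delta,n,d$.*

*Proof.* Let $v\in\{0,\dots,d\}^n\setminus\{0\}$. Partition $\mathcal C\cap\mathbb Z^n$ into maximal progressions $\{y+uv:1\le u\le X\}$. Each begins within distance $d$ of the boundary of $\mathcal C$, so there are $O(P^{n-1})$ of them. On one of them the sum has modulus $\gg P$. For this progression, $X\asymp P$ and $|y|\ll P$.

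Write $g(y+uv)=\sum_jc_{j,v}u^j$. Apply the one-variable inequality for each $v$, and multiply the denominators together. We obtain $q_0\ll1$ with
$$\|q_0c_{j,v}\|\ll P^{-j}\qquad\text{for all }v\text{ and }1\le j\le d.$$

Let $g_j$ be the degree $j$ part of $g$. By the binomial theorem,
$$c_{j,v}=g_j(v)+\sum_{|\mathbf i|_1>j}z_{\mathbf i,j,v}\,\omega_{\mathbf i},\qquad z_{\mathbf i,j,v}\in\mathbb Z,\quad z_{\mathbf i,j,v}\ll P^{|\mathbf i|_1-j}.\tag{6}$$
Interpolation on the grid $\{0,\dots,d\}^n$ gives a positive integer $E=E(n,d)$ with the following property: whenever $|\mathbf i|_1=j\ge1$, the number $E\omega_{\mathbf i}$ is a fixed integer linear combination of the values $g_j(v)$.

We show by descending induction on $j$ that $\|E^{d-j+1}q_0\omega_{\mathbf i}\|\ll P^{-j}$ whenever $|\mathbf i|_1=j$. The bounds in degrees above $j$, together with (6), give $\|E^{d-j}q_0g_j(v)\|\ll P^{-j}$ for every $v$. Interpolation then completes the step. Finally take $q=E^dq_0$. ∎

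**Lemma 10.** *Assume (I). For each $A\ge1$,*
$$\lim_{Y\to\infty}\limsup_{P\to\infty}\ P^{dR}\int_{YP^{-d}\le|\alpha|\le A}|S(\alpha)|\,d\alpha=0.$$

*Proof.* Fix $\delta\in(0,1]$. By Lemma 7 there are $Y_0$ and $a\in(0,1)$, independent of $P$, such that $|S(\alpha)|\le\delta$ for $Y_0P^{-d}\le|\alpha|\le a$.

We claim that $|S(\alpha)|\le\delta$ also holds for $a\le|\alpha|\le A$ once $P$ is large. Otherwise it fails along sequences $P_r\to\infty$ and $\alpha_r\to\alpha\ne0$. Lemma 9 gives bounded positive integers $q_r$ such that each nonconstant coefficient of $q_r\alpha_r\cdot f$ is within $O(P_r^{-1})$ of an integer. On a subsequence $q_r=q$ is constant. In the limit, all nonconstant coefficients of $q\alpha\cdot f$ are integers, contradicting (I).

By Lemma 8, the limit superior is therefore $O_A(\delta^{1-dR/\kappa})$ for all $Y\ge Y_0$. Let $\delta\to0$. ∎

## 5. Proof of Theorem 1 and its corollary

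We assume (3) and (I). Put $I(\gamma)=\int_{\mathcal B}e(\gamma\cdot F(u))\,du$. Comparing a Riemann sum with its integral gives
$$S(P^{-d}\gamma)=I(\gamma)+O_Y(P^{-1})\qquad(|\gamma|\le Y).\tag{7}$$
Apply Lemma 7 with $\beta=P^{-d}\gamma$ and let $P\to\infty$. This gives $I(\gamma)\ll\min(1,|\gamma|^{-2\kappa})$, so $I$ is integrable. Hence the image of Lebesgue measure on $\mathcal B$ under $F$ has the bounded continuous density
$$J(y)=\int_{\mathbb R^R}I(\gamma)e(-\gamma\cdot y)\,d\gamma.$$
If $F$ is a submersion at an interior point $u$ of $\mathcal B$, then $\{x\in\mathcal B:|F(x)-F(u)|<r\}$ has volume $\gg r^R$ for small $r$. Thus $J(F(u))>0$.

Let $\phi$ be a continuous integrable function on $\mathbb R^R$ whose Fourier transform has compact support. By Fourier inversion,
$$P^{dR-n}\sum_{x\in P\mathcal B}\phi(f(x)-\tau)=\int_{\mathbb R^R}\widehat\phi(P^{-d}\gamma)\,S(P^{-d}\gamma)\,e(-\gamma\cdot P^{-d}\tau)\,d\gamma.$$
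Use (7) for $|\gamma|\le Y$ and Lemma 10 for $|\gamma|>Y$. Letting first $P$ and then $Y$ tend to infinity, we obtain
$$P^{dR-n}\sum_{x\in P\mathcal B}\phi(f(x)-\tau)=J(P^{-d}\tau)\int\phi+o(1).\tag{8}$$
This is uniform in $\tau$, which enters only through a factor of modulus one.

Write $\Omega=\Omega_1\times\dots\times\Omega_R$ and let $0<\varepsilon<1$. Selberg's construction [Mo, Chapter 1] gives continuous integrable functions $u_i^\pm$, with compactly supported Fourier transforms, such that $u_i^-\le1_{\Omega_i}\le u_i^+$ and $\int(u_i^+-u_i^-)\le\varepsilon$. Put
$$\phi^+(y)=\prod_iu_i^+(y_i),\qquad\phi^-(y)=\phi^+(y)-\sum_i(u_i^+-u_i^-)(y_i)\prod_{j\ne i}u_j^+(y_j).$$
Then $\phi^-\le1_\Omega\le\phi^+$ and $\int\phi^\pm=\operatorname{vol}\Omega+O_\Omega(\varepsilon)$. Apply (8) to $\phi^\pm$ and let $\varepsilon\to0$. Since $J$ is bounded, this proves Theorem 1, under the weaker hypothesis (3). ∎

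*Proof of the Corollary.* Take $\mathcal B=[-1,1]^n$. Condition (I) holds by assumption.

Suppose $F$ takes both signs. The real algebraic set $\nabla F=0$ lies in $F=0$ and has codimension at least two. Its complement is therefore connected, and $F$ takes both signs on it. So $F$ has a nonsingular real zero, which we may scale into the interior of $\mathcal B$. Hence $J(0)>0$. Apply Theorem 1 with $\tau=0$ and any bounded open interval $\Omega$.

Suppose $F\ge0$. Choose an interior point $u$ with $y=F(u)>0$. Euler's identity gives $\nabla F(u)\ne0$, so $J(y)>0$. Apply Theorem 1 with $\Omega=[0,\eta]$ and $P=(\tau/y)^{1/d}$. ∎

## 6. Arbitrary real cubic forms

For a cubic form $C$, write $m=m_C$ and
$$T(u,v,w)=D_uD_vD_wC=w\cdot m(u,v).$$
This is a symmetric trilinear form on $\mathbb C^n$, and $T(x,x,x)=6C(x)$. Define
$$a(C)=\max\{\dim U+\dim K:\ U,K\subset\mathbb C^n\text{ subspaces with }T(U,K,K)=0\}.$$
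We show that the circle method applies when $a(C)$ is small, and that Minkowski's theorem applies when it is large.

**Lemma 11.** *Every cubic form satisfies $\lambda(C)\ge2n-a(C)$.*

*Proof.* Fix $N$. For $x\in A_N^n$ and $1\le s\le N$, let $H_s(x)$ be the $\mathbb C$-linear endomorphism
$$y\mapsto m(x\bmod t^s,\,y)$$
of $A_s^n$. Partition $A_N^n\cong\mathbb C^{nN}$ into finitely many smooth irreducible locally closed subvarieties $X$, on each of which all the $H_s$ have constant rank. The part of $Z_N(C)$ above $X$ has dimension $\dim X+\dim\ker H_N(x)$, for any $x\in X$. It suffices to bound this by $Na(C)$.

Fix $x\in X$, and let $\mathcal T\subset A_N^n$ be the tangent space of $X$ at $x$. Define subspaces of $\mathbb C^n$ by
$$U_s=\{\text{coefficient of }t^{s-1}\text{ in }u:\ u\in\mathcal T\cap t^{s-1}A_N^n\},\qquad K_s=\{y(0):y\in\ker H_s(x)\}.$$
Filtering $\mathcal T$ by powers of $t$ gives $\dim X=\sum_s\dim U_s$.

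Multiplication by $t$ identifies $\ker H_{s-1}(x)$ with the kernel of the evaluation map $\ker H_s(x)\to K_s$, where we set $\ker H_0(x)=0$. Hence $\dim\ker H_N(x)=\sum_s\dim K_s$. It is therefore enough to show that $T(U_s,K_s,K_s)=0$ for each $s$.

Since $H_s$ has constant rank on $X$, its kernels form a vector bundle over $X$. Let $u\in\mathcal T$ and $y,z\in\ker H_s(x)$. Extend $y$ to a local section of this bundle, and differentiate the equation $H_s(x)y=0$ in the direction $u$. We get
$$m(u,y)+m(x,y')=0\quad\text{in }A_s^n$$
for some $y'\in A_s^n$. Take the dot product with $z$. By symmetry of $T$,
$$T(u,y,z)=-y'\cdot m(x,z)=0\quad\text{in }A_s.$$
If $u\equiv t^{s-1}u_0\pmod{t^s}$, this says that $T(u_0,y(0),z(0))=0$, as required. ∎

**Lemma 12.** *Let $C$ be a real cubic form with $|C(x)|\ge\eta>0$ for all $x\in\mathbb Z^n\setminus\{0\}$. Then $a(C)\le4n/3$.*

*Proof.* Let $e_1,\dots,e_n$ be the standard basis, and give trilinear forms the norm
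$$\|T\|_2^2=\sum_{i,j,l}|T(e_i,e_j,e_l)|^2.$$
For $g\in\mathrm{SL}_n(\mathbb R)$ put $T^g(u,v,w)=T(gu,gv,gw)$. By Minkowski's theorem there is a nonzero integer point $x=gy$ with $|y|\le1$. Thus
$$6\eta\le|T^g(y,y,y)|\le n^{3/2}\|T^g\|_2.$$
So the closure of the orbit $\{T^g\}$ does not contain $0$. Let $T_0\ne0$ be a point of least norm in this closure. The closure is invariant under $\mathrm{SL}_n(\mathbb R)$.

Define a real symmetric matrix $M$ by
$$M_{ii'}=\sum_{j,l}T_0(e_i,e_j,e_l)\,T_0(e_{i'},e_j,e_l).$$
For a real matrix $Y$ of trace zero, the derivative of $\|T_0^{\exp(rY)}\|_2^2$ at $r=0$ is $6\operatorname{tr}(YM)$. It vanishes by minimality. Hence $M=cI$, where $c=\|T_0\|_2^2/n>0$.

It follows that, for every Hermitian unit vector $v\in\mathbb C^n$, the matrix of $T_0(v,\cdot,\cdot)$ has squared Frobenius norm $c$. This norm is invariant under unitary changes of basis. So every unitary basis $v_1,\dots,v_n$ of $\mathbb C^n$ satisfies
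$$\sum_{j,l}|T_0(v_i,v_j,v_l)|^2=c\qquad(1\le i\le n).\tag{9}$$

Each $T^g$ has a pair of subspaces as in the definition of $a(C)$, with dimensions summing to $a(C)$. Complex Grassmannians are compact, so there are also $U,K$ with
$$T_0(U,K,K)=0,\qquad\dim U+\dim K=a(C).$$
Put $V_0=U\cap K$ and $V_1=U+K$. By symmetry, $T_0(V_0,V_0,V_1)=0$.

Choose a unitary basis adapted to the flag $V_0\subset V_1\subset\mathbb C^n$. Give $v_i$ the weight $w_i=0$, $1$ or $2$ according as it lies in $V_0$, in $V_1\setminus V_0$, or outside $V_1$. Then
$$\sum_iw_i=2n-\dim V_0-\dim V_1=2n-a(C),$$
and $T_0(v_i,v_j,v_l)=0$ unless $w_i+w_j+w_l\ge2$. By (9),
$$2cn\le\sum_{i,j,l}(w_i+w_j+w_l)\,|T_0(v_i,v_j,v_l)|^2=3c\,(2n-a(C)).$$
This gives $a(C)\le4n/3$. ∎

*Proof of Theorem 2.* Suppose that $n\ge37$ and that $|C(x)|\ge\eta>0$ for all $x\in\mathbb Z^n\setminus\{0\}$. Lemmas 11 and 12 give
$$\lambda(C)\ge\frac{2n}3>24=3\cdot2^3.$$
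So (3) holds with $d=3$ and $R=1$.

A rational cubic form in at least $16$ variables has a nontrivial integer zero [D1]. Hence $C$ is not a multiple of a rational form, and (I) holds.

We next find a nonsingular real zero. Since its degree is odd, $C$ has a real zero $b\ne0$. If $b$ is singular, choose real coordinates with $b=e_1$, and write
$$C=x_1Q(x')+C'(x'),\qquad x'=(x_2,\dots,x_n).$$
If $Q=0$, then $|C|<\eta$ on an infinite cylinder around $\mathbb Rb$. By Minkowski's theorem this cylinder contains a nonzero point of the original lattice, a contradiction. So we can choose $x'$ with $Q(x')\ne0$. Then $x_1=-C'(x')/Q(x')$ gives a nonsingular real zero.

Consequently $J(0)>0$ for $\mathcal B=[-1,1]^n$. Theorem 1, as proved under (3), now gives
$$\#\{x\in\mathbb Z^n:|x|\le P,\ |C(x)|<\eta\}\sim2\eta J(0)P^{n-3}.$$
By assumption the left side equals $1$ for every $P$. This contradiction proves the theorem. ∎
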